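# Multi-point Shen–Larsson modules and the simple non-faithful modules over Lie algebras of vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Zhao proved that the Shen–Larsson module over the Witt algebra attached to an infinite-dimensional simple $\mathfrak{gl}_n$-module is irreducible. We give a necessary and sufficient irreducibility criterion for a much larger class of modules, allowing any smooth affine variety, jets of any order, and any number of points. We then prove that this construction yields every simple module with nonzero annihilator in the enveloping algebra, and we determine all isomorphisms. No weight or finiteness hypothesis is needed.

## 1. Introduction

Let $X$ be a smooth irreducible complex affine variety of dimension $n\ge1$. Put $A=\mathbb C[X]$, $\mathcal V=\operatorname{Der}A$ and $U=U(\mathcal V)$, and let $\mathcal D$ be the ring of differential operators on $X$. For the torus $X=(\mathbb C^\times)^n$, $\mathcal V$ is the Witt algebra $\mathcal W_n$.

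### 1.1. Previous results

Shen [Sh] and Larsson [La] attached a weight $\mathcal W_n$-module $F^\alpha(V)$ to a $\mathfrak{gl}_n$-module $V$ and $\alpha\in\mathbb C^n$. Eswara Rao [ER] decided its irreducibility for finite-dimensional $V$. Liu and Zhao [LZ] proved that it is irreducible for every infinite-dimensional simple $V$. The strongest related results known to me are the following.

* On the torus and on affine space, Liu, Lü and Zhao [LLZ2] decided the irreducibility of $P\otimes V$ for a simple $\mathcal D$-module $P$ and a simple $\mathfrak{gl}_n$-module $V$.
* On general $X$, Billig, Nilsson and Zaidan [BNZ] proved that gauge modules attached to finite-dimensional simple $V$ are irreducible outside the de Rham complex. These modules are finitely generated over $A$.
* Higher jets were treated for modules induced from a point [Ru], and for $n=1$ in [LLZ1, LL]. Lü and Zhao [LüZ] treated a Virasoro family that is a precursor of the case $n=1$, $r=2$ of Corollary C below.
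* Classification theorems in terms of these modules [BF, XL, GS] assume finite-dimensional weight spaces.
* For $n=1$, nonzero ideals of the enveloping algebra of the Witt algebra are known to be large [IS, Pe]. Pham [Ph] classified the primitive ideals of its images under the one-point orbit homomorphisms.

### 1.2. Definitions

Let $A_r=A^{\otimes r}=\mathbb C[X^r]$. Let $I_{ij}\subset A_r$ be the ideal of the diagonal $\{x_i=x_j\}$. Put $I=I_{12}\subset A_2$ and
$$\mathfrak d=\mathfrak d_r=\prod_{i<j}I_{ij}\qquad(\mathfrak d_1=A).$$
The diagonal action of $\mathcal V$ on $A_r$ preserves these ideals. Let $\mathcal E_r=A_r\#U$ be the smash product.

An *$A\mathcal V$-module* [BFN] is a module over $A\#U$. It has *order $\le s$* if it is killed by $I^{s+1}(A\otimes\mathcal V)\subset A\#U$. Let $R_s$ be the quotient of $A\#U$ by the ideal that this space generates. Then $R_0=\mathcal D$, and Shen–Larsson modules have order $\le1$.

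An **$r$-point module** is a module over $R_s^{\otimes r}$ for some $s$. It carries $r$ commuting $A\mathcal V$-actions $\rho_1,\dots,\rho_r$, called *slots*. It is an $\mathcal E_r$-module, with $\xi\in\mathcal V$ acting as $\sum_i\rho_i(\xi)$. We call it **tight** if it is simple over $\mathcal E_r$. For $r=1$, tight just means simple. Permuting the slots by $\sigma\in S_r$ gives the *twist* $M^\sigma$.

Slot $i$ of $M\neq0$ is **de Rham of degree $k$** if $M\cong\Omega^k\otimes_iP$ for an $r$-point module $P$ whose slot $i$ has order $0$. Here $\Omega^k$ is the module of $k$-forms, and $\otimes_i$ is the tensor product over $A$ in slot $i$. Both $k$ and $P$ are canonical (Section 2), so we can raise or lower the degree of such a slot. The de Rham differential
$$d_i:\Omega^k\otimes_iP\to\Omega^{k+1}\otimes_iP$$
is $\mathcal V$-linear.

Let $M$ be tight. Let $M^+$ be obtained by raising every de Rham slot of degree $0$ to degree $1$. Call $M$ *reduced* if it has no de Rham slot of degree $0$. In that case, let $M^-$ be obtained by lowering every de Rham degree by one, and put
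$$M^\circ=\Big(\prod_{i\text{ de Rham}}d_i\Big)M^-\subset M .$$
If there is no de Rham slot, then $M^\circ=M$.

### 1.3. New results

**Theorem A (irreducibility).** *An $r$-point module $M$, $r\ge1$, is a simple $\mathcal V$-module if and only if the following conditions hold.*

1. *$M$ is tight and is not the one-point module $A$.*
2. *Every de Rham slot has degree $0$ or $n$, and for each slot $i$ of degree $n$ the differential $d_i$ maps onto $M$.*
3. *$(M^+)^\sigma\not\cong M^+$ for all $\sigma\neq1$ in $S_r$.*

The case $r=1$ says that a simple $A\mathcal V$-module of any finite order, on any $X$, is simple over $\mathcal V$ unless it is a term of a de Rham complex. This already contains the irreducibility theorems of [LZ, LLZ2, BNZ].

A *symmetric $r$-point module* is a module $\mathbf M$ over some $R_s^{\otimes r}\rtimes S_r$. If it is simple over $\mathcal E_r\rtimes S_r$, it is a finite direct sum of twists of one tight module (Lemma 3). Call $\mathbf M$ **admissible** if, in addition, that tight module is reduced. Define $\mathbf M^\circ$ summand by summand, and put
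$$L(\mathbf M)=(\mathbf M^\circ)^{S_r}.$$
For $r=0$ we take $\mathbf M=L(\mathbf M)=\mathbb C$.

**Theorem B (classification).** *The map $\mathbf M\mapsto L(\mathbf M)$ is a bijection from the isomorphism classes of admissible modules, over all $r\ge0$, to the isomorphism classes of simple $\mathcal V$-modules with nonzero annihilator in $U$.*

Theorem B is a reduction: it does not list simple $\mathcal D$-modules or simple modules over finite-dimensional Lie algebras. It says nothing about faithful simple modules.

On the torus, Theorem A gives explicit weight modules. Let $D(u,m)=x^m\sum_au_ax_a\partial/\partial x_a$ for $u\in\mathbb C^n$, $m\in\mathbb Z^n$. For $s\ge 1$, let $\mathfrak g_s$ be the Lie algebra of formal vector fields in $y_1,\dots,y_n$ vanishing at $0$, modulo those vanishing to order $s+1$. Put
$$\gamma(u,m)=(e^{(m|y)}-1)\sum_au_a\,\partial/\partial y_a\in\mathfrak g_s .$$
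In $\mathfrak g_1=\mathfrak{gl}_n$ this is $mu^T$. We regard $\Lambda^k=\Lambda^k\mathbb C^n$ as a $\mathfrak g_s$-module through $\mathfrak g_1$.

Fix $\alpha\in\mathbb C^n$, points $\lambda_1,\dots,\lambda_r\in(\mathbb C^\times)^n$, and arbitrary simple $\mathfrak g_s$-modules $V_1,\dots,V_r$. Let $F_\nu$ be the space of polynomial maps
$$\{(p_1,\dots,p_r)\in(\mathbb C^n)^r:\ p_1+\dots+p_r=\nu\}\to V_1\otimes\dots\otimes V_r .$$
Put $F=\bigoplus_{\nu\in\alpha+\mathbb Z^n}F_\nu$, and let $D(u,m):F_\nu\to F_{\nu+m}$ act by
$$(D(u,m)\varphi)(p)=\sum_{i=1}^r\lambda_i^m\Big((u\,|\,p_i-m)+\gamma(u,m)\big|_{V_i}\Big)\varphi(p_1,\dots,p_i-m,\dots,p_r).$$
For $r=s=1$ and $\lambda_1=1$ this is $F^\alpha(V_1)$. For $r\ge2$ all weight spaces are infinite-dimensional, even if the $V_i$ are finite-dimensional.

**Corollary C.** *For $r=1$, $F$ is reducible exactly when $V_1\cong\Lambda^k$ and either $0<k<n$ or $\alpha\in\mathbb Z^n$. For $r\ge2$, $F$ is irreducible exactly when all of the following hold:*

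* *the $\lambda_i$ are pairwise distinct;*
* *no $V_i$ is isomorphic to $\Lambda^k$ with $1\le k\le n$;*
* *there are no $\sigma\ne1$ in $S_r$ and $\zeta\in(\mathbb C^\times)^n$ with $\lambda_{\sigma(i)}=\zeta\lambda_i$ and $V_{\sigma(i)}\cong V_i$ for all $i$.*

**Corollary D.** *Every nonzero primitive ideal of $U(\mathcal W_n)$ is the annihilator of a simple weight module, namely the trivial module or a simple submodule of some $F$.*

**Sources of ideas.** Lemma 1 is a coordinate-free, higher-order form of the coefficient extraction in [LZ]; compare the differentiators of [BF] and, for $n=1$, [PTi]. Proposition 9 uses a multi-point dual version of the $A$-cover of [BF]. Killing lower PBW terms by adjoint operators also occurs in [PTa], and [PS] proves an analogue of Proposition 8 for loop algebras. Configuration spaces entered the representation theory of diffeomorphism groups in [VGG].

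We use Dixmier's lemma freely: a simple module over a complex algebra of countable dimension has only scalar endomorphisms.

## 2. The structure of one slot

Let $\mu:\mathcal V^{\otimes m}\to U$ be multiplication. Note that $\mathcal V^{\otimes m}$ is a finitely generated projective $A_m$-module. For $f\in A$ put
$$\delta f=1\otimes f-f\otimes1,\qquad e_s(f,\xi)=(\delta f)^s(1\otimes\xi)\in A\otimes\mathcal V\subset A\#U.$$
Elements of $I(A\otimes\mathcal V)$ commute with $A$. By polarization, $I^s/I^{s+1}$ is spanned over $A$ by the elements $(\delta f)^s$. Define
$$T_0=Q_0=\mathcal V,\qquad T_s=I^{2s}\mathcal V^{\otimes2},\quad Q_s=T_s/IT_s\quad(s\ge1).$$
These are $A\mathcal V$-modules, with $A$ acting on the first factor and $\mathcal V$ by the adjoint action.

**Lemma 1.** *Let $s\ge1$.*

(a) *For each $m$ there is $p$ such that $\mu\big((\sum_{a<b}I_{ab})^p\,\mathcal V^{\otimes m}\big)=0$ in $R_s$.*

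(b) *$\mu$ induces an $A$-linear, $\mathcal V$-equivariant map $c_s:Q_s\to R_s$. Its image commutes with $A$, and*
$$c_s\big((\delta f)^{2s}\,\xi\otimes\eta\big)=(-1)^s\binom{2s}{s}\big(e_s(f,\xi)-\delta_{s,1}\,\xi(f)\big)\,e_s(f,\eta).\tag{1}$$

*Proof.* Multiplication $A\otimes\mathcal V\to R_s$ kills $I^{s+1}(A\otimes\mathcal V)$. Multiplication $\mathcal V\otimes A\to R_s$ kills $I^{s+1}(\mathcal V\otimes A)$, because $\xi\cdot g=g\cdot\xi+\xi(g)$ and the map $\xi\otimes g\mapsto\xi(g)$ kills $I^2(\mathcal V\otimes A)$. Hence multiplication
$$\mathcal V\otimes A\otimes\mathcal V\otimes\dots\otimes A\otimes\mathcal V\to R_s$$
kills all multiples of each $I_{a,a+1}^{s+1}$. The $I_{a,a+1}$ generate the ideal of the small diagonal. Putting $1$ in each $A$-position proves (a).

On $\mathcal V\otimes A\otimes\mathcal V$, the inclusion $I_{13}\subset I_{12}+I_{23}$ gives $\mu(IT_s)=0$ in $R_s$. Write $f_a$ for $f$ in position $a$. In the binomial expansion of
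$$(f_3-f_1)^{2s}=\big((f_3-f_2)-(f_1-f_2)\big)^{2s}$$
only the middle term survives, and it gives (1). The right side of (1) commutes with $A$, and $e_s(f,g\xi)=g\,e_s(f,\xi)$ in $R_s$. This gives $A$-linearity. Equivariance is inherited from $\mu$. ∎

The **level** of slot $i$ is the largest $\ell\ge1$ with $\rho_i\mu(T_\ell)\ne0$, or $0$ if there is none. By Lemma 1 it is finite.

Let $P$ be a $\mathcal D$-module, and write $\iota_\xi$ for contraction. On $\Omega^k\otimes_AP$ we have
$$\xi=d\iota_\xi+\iota_\xi d,\qquad e_1(f,\xi)=df\wedge\iota_\xi,\qquad [d,f]=df\wedge{}.\tag{2}$$
So this module has order $\le1$. It has level $0$ by (1), since $e_1(f,\xi)-\xi(f)=-\iota_\xi\circ(df\wedge)$.

The action on $\Omega^1$ identifies $\mathfrak e=I(A\otimes\mathcal V)/I^2(A\otimes\mathcal V)$ with the Lie algebra $\operatorname{End}_A\Omega^1$. Since $\Lambda^k$ is a simple $\mathfrak{gl}_n$-module, $\mathfrak e$ generates $\operatorname{End}_A\Omega^k$ as a unital $A$-algebra. Thus, for $M=\Omega^k\otimes_AP$, the identity element of $\mathfrak e$ acts as $k$, and $P=\operatorname{Hom}_{A,\mathfrak e}(\Omega^k,M)$.

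This shows that $k$ and $P$ are canonical. Consequently, changes of degree, differentials and contractions in different slots commute, and they are compatible with morphisms and twists.

**Lemma 2.** *Let $M$ be a simple $r$-point module. A slot of level $0$ is de Rham. A slot $i$ of level $\ell\ge1$ has order $\le\ell$ and satisfies $\rho_i(c_\ell(Q_\ell))M=M$.*

*Proof.* We suppress $\rho_i$. Choose $s\ge1$ minimal such that the slot has order $\le s$. The space $c_s(Q_s)M$ is a submodule. If it is nonzero, it equals $M$ and the level is $s$. Assume that it is zero. We show that the slot is de Rham.

Suppose $s\ge2$, and let $\mathfrak n$ be the image of $I^s(A\otimes\mathcal V)$ in $\operatorname{End}M$. As an $A$-module it is generated by finitely many $e_s(f,\xi)$, each of square zero by (1). On $I(A\otimes\mathcal V)$, the commutator in $A\#U$ is the bracket of vector fields on $X\times X$ tangent to the second factor. Hence
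$$[I^s(A\otimes\mathcal V),I^s(A\otimes\mathcal V)]\subset I^{2s-1}(A\otimes\mathcal V).$$
Since $2s-1\ge s+1$, the space $\mathfrak n$ is commutative, and therefore nilpotent. But $\mathfrak nM$ is a submodule, so $\mathfrak nM=0$. This contradicts the minimality of $s$.

So $s=1$, and $\mathfrak e$ acts $A$-linearly on $M$. Cover $X$ by principal open sets $X_h$ on which $\Omega^1$ has a basis $df_1,\dots,df_n$ with $f_a\in A$. Let $\partial_1,\dots,\partial_n$ be the dual basis. The matrix units $E_{ab}=e_1(f_a,\partial_b)$ define an action of $\mathfrak{gl}_n$ on $M_h$, and (1) gives
$$E_{ab}^2=\delta_{ab}E_{ab}.$$
By PBW this action is locally finite. Each $E_{aa}$ is diagonalizable with eigenvalues in $\{0,1\}$. Hence $M_h$ is a direct sum of exterior powers.

The identity element of $\mathfrak e$ is $\mathcal V$-invariant, so it acts on $M$ by a scalar $k$. Only $\Lambda^k$ can therefore occur. Put $P=\operatorname{Hom}_{A,\mathfrak e}(\Omega^k,M)$. This is an $r$-point module whose slot $i$ has order $0$. The evaluation map $\Omega^k\otimes_iP\to M$ is an isomorphism on each $X_h$, hence an isomorphism. ∎

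## 3. Tight modules

Call an $A_r$-module *torsion-free* if no nonzero vector is killed by $\mathfrak d$. For $p\ge1$ put
$$Z_p=(I_{1,r+1}\cdots I_{r,r+1})^p(A_r\otimes\mathcal V)\subset\mathcal E_r .$$
Elements of $Z_p$ induce the zero derivation of $A_r$, so they commute with $A_r$.

**Lemma 3.**

(a) *For each $s$ there is $N$ such that $\mathfrak d^N\rho_i(\mathcal V)$ lies in the image of $\mathcal E_r\to R_s^{\otimes r}$ for all $i$. If an $\mathcal E_r$-submodule $K$ of an $r$-point module satisfies $\mathfrak dK=K$, then it is an $r$-point submodule. Every $\mathcal E_r$-linear map from such a $K$ to an $r$-point module respects all slots.*

(b) *A tight module $M$ is torsion-free and satisfies $\mathfrak dM=M$. The same holds for a symmetric module that is simple over $\mathcal E_r\rtimes S_r$. Such a symmetric module is a finite direct sum of twists of one tight module.*

(c) *A simple $\mathcal E_r$-module $M$ with $\mathfrak dM\ne0$ and $Z_pM=0$ extends to a tight $r$-point module.*

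*Proof.* Consider the diagonal map
$$\Delta:(A_r\otimes\mathcal V)/Z_p\longrightarrow\bigoplus_{i=1}^r(A_r\otimes\mathcal V)\big/I_{i,r+1}^p(A_r\otimes\mathcal V).$$
It is a morphism of Lie–Rinehart algebras over $A_r$, where the $i$th summand on the right differentiates the $i$th variable. Modules over the right side are exactly the $R_{p-1}^{\otimes r}$-modules.

After inverting any nonzero $h\in\mathfrak d$, the ideals $I_{i,r+1}$ become pairwise comaximal. So $\Delta$ becomes an isomorphism, by the Chinese remainder theorem.

(a) Take $p=s+1$. The cokernel of $\Delta$ is finitely generated over $A_{r+1}$, so it is killed by some $\mathfrak d^N$. This is the first claim. For $g\in\mathfrak d^N$, the element
$$\rho_i(\xi)g=g\rho_i(\xi)+[\rho_i(\xi),g]$$
also lies in the image of $\mathcal E_r$. Since $K=\mathfrak d^NK$, the other claims follow.

(b) The ideal $\operatorname{Ann}_{A_r}M$ is proper and stable under all derivations of $A_r$, so it is zero. Both $\mathfrak dM$ and $\{v:\mathfrak dv=0\}$ are $\mathcal E_r$-submodules, and they are $S_r$-stable in the symmetric case. Simplicity gives the first two claims.

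By Clifford's theorem, a simple $\mathcal E_r\rtimes S_r$-module is a finite direct sum of twists of one simple $\mathcal E_r$-module. Each summand $K$ satisfies $\mathfrak dK=K$, so (a) applies.

(c) As in (b), $M$ is torsion-free and $\mathfrak dM=M$. So $M$ embeds in $\bigoplus_hM_h$, where $h$ runs over finitely many generators of $\mathfrak d$. Each $M_h$ is an $r$-point module through the isomorphism $\Delta_h$. Now apply (a). ∎

**Lemma 4.** *Let $P$ be an $r$-point module whose slot $i$ has order $0$.*

(a) *For $0\le k\le n$, $P$ is tight if and only if $\Omega^k\otimes_iP$ is tight.*

(b) *If $P$ is tight and is not the one-point module $A$, then $d_i$ is injective on $P$.*

*Proof.* (a) Since $\Omega^k$ is faithfully flat, a proper nonzero $\mathcal E_r$-submodule of $P$ gives one of $\Omega^k\otimes_iP$.

Conversely, let $P$ be tight and let $K\subset\Omega^k\otimes_iP$ be a nonzero $\mathcal E_r$-submodule. The algebra $B=\operatorname{End}_A\Omega^k$ is spanned over $A$ by products of boundedly many operators $e_1(f,\xi)$, and these commute with $A_r$. By Lemma 3(a),
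$$K':=\mathfrak d^NBK\subset K$$
for large $N$. The space $K'$ is stable under $\mathcal E_r$ and $B$, and it is nonzero by torsion-freeness.

By Morita equivalence, $K'=\Omega^k\otimes_iP'$, where $P'$ is the contraction of $K'$ with the $A$-dual of $\Omega^k$. Contraction is equivariant, so $P'$ is a nonzero $\mathcal E_r$-submodule of $P$. Thus $P'=P$, and $K$ is the whole module.

(b) Suppose $K=\ker d_i=\{v:\rho_i(\mathcal V)v=0\}$ is nonzero. It is stable under the other slots. The map $A\otimes K\to P$, $f\otimes v\mapsto\rho_i(f)v$, is a morphism of $r$-point modules, so it is surjective. It is injective because $A$ is a simple $\mathcal D$-module with only scalar endomorphisms.

If $r=1$, this gives $P\cong A$. If $r\ge2$ and $j\ne i$, it gives $P/I_{ij}P\cong K\neq0$, contradicting $\mathfrak dP=P$. ∎

## 4. Separating the points

For $\ell=(\ell_1,\dots,\ell_r)\in\mathbb Z_{\ge0}^r$, $r\ge 1$, define the $\mathcal E_r$-modules
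$$T_\ell=T_{\ell_1}\otimes\dots\otimes T_{\ell_r},\qquad Q_\ell=Q_{\ell_1}\otimes\dots\otimes Q_{\ell_r}.$$
For $\sigma\in S_r$ put $\pi_\sigma(t_1\otimes\dots\otimes t_r)=\prod_i\rho_{\sigma(i)}\mu(t_i)$.

**Lemma 5.** *Fix $\ell$ and $s\geq 1$. There is $N$ such that, for each $t\in\mathfrak d^NT_\ell$, some $u_t\in U$ acts*

* *as $\sum_{\sigma\in S_r}\pi_\sigma(t)$ on every $R_s^{\otimes r}$-module, and*
* *as zero on every $R_s^{\otimes r'}$-module with $r'<r$.*

*Proof.* We have $T_\ell\subset\mathcal V^{\otimes m}$, where the positions $1,\dots,m$ are divided into $r$ nonempty blocks. The ring $A_r$ acts through the first position of each block. For $\phi:\{1,\dots,m\}\to\{1,\dots,r'\}$ with $r'\le r$, put
$$\Pi_\phi(\xi_1\otimes\dots\otimes\xi_m)=\rho_{\phi(1)}(\xi_1)\cdots\rho_{\phi(m)}(\xi_m),\qquad J_\phi=\sum_{a<b,\ \phi(a)=\phi(b)}I_{ab}.$$
On an $R_s^{\otimes r'}$-module, $\mu(t)$ acts as $\sum_\phi\Pi_\phi(t)$. Applying Lemma 1(a) to each fibre of $\phi$, we find $p$ such that
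$$\Pi_\phi(J_\phi^p\,\mathcal V^{\otimes m})=0\quad\text{for all }\phi.\tag{3}$$

Call $\phi$ *good* if its fibres are exactly the blocks. Good maps exist only for $r'=r$. They correspond to the elements of $S_r$, and they all have the same ideal $J_\phi=J$.

Any other $\phi$ has at most $r$ fibres, so its fibres cannot refine the blocks. It therefore identifies two positions in different blocks. Hence $J_\phi\supset K$, where $K$ is the product of the $I_{ab}$ over pairs $a<b$ in different blocks.

The ideal $\mathfrak d$ vanishes on the common zeros of $J$ and $K$. By the Nullstellensatz, $\mathfrak d^N\subset K^p+J^p$ for some $N$. Given $t\in\mathfrak d^NT_\ell$, write $t=t'+t''$ with $t'\in K^p\mathcal V^{\otimes m}$ and $t''\in J^p\mathcal V^{\otimes m}$. By (3), $\Pi_\phi(t')$ equals $\Pi_\phi(t)$ for good $\phi$ and vanishes for all other $\phi$. Take $u_t=\mu(t')$. ∎

Write $\operatorname{tr}=\sum_{\sigma\in S_r}\sigma$. On a symmetric module we have $\pi_\sigma(t)=\sigma\pi_1(t)\sigma^{-1}$. Therefore
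$$u_tv=\operatorname{tr}(\pi_1(t)v)\quad\text{for }S_r\text{-invariant }v.\tag{4}$$

## 5. Simplicity and isomorphisms

Let $\mathbf M$ be admissible with $r\ge1$. The level vectors of its tight summands form one $S_r$-orbit $O$. Put
$$T=\bigoplus_{\ell\in O}T_\ell,\qquad Q=\bigoplus_{\ell\in O}Q_\ell .$$
These are $\mathcal E_r\rtimes S_r$-modules. Write $t\mapsto\bar t$ for the projection $T\to Q$. Choose $N$ that works in Lemma 5 for all $\ell\in O$, and define $u_t$ for $t\in\mathfrak d^NT$ by summing over components.

For tight $M$, let $M^{\rm cl}$ be the common kernel of the $d_i$ over its de Rham slots. Define $\mathbf M^{\rm cl}$ summand by summand. It is a $\mathcal V$-submodule containing $\mathbf M^\circ$.

For $q=q_1\otimes\dots\otimes q_r\in Q_\ell$, define an operator $b(q)$ on $\mathbf M$ as follows. It is zero on tight summands whose level vector is not $\ell$. On the others it is
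$$b(q)=\prod_{\ell_i=0}d_i\,\iota_{i,q_i}\ \prod_{\ell_i\ge1}\rho_i(c_{\ell_i}(q_i)),$$
where $\iota_{i,q_i}$ is contraction in slot $i$. This makes sense by Lemma 2. By naturality, these constructions do not depend on the decomposition of $\mathbf M$. They have three properties.

**(i)** We have $b(gq)=b(q)g$ for $g\in A_r$, and $(q,v)\mapsto b(q)v$ is equivariant for $\mathcal V$ and $S_r$. This follows from Lemma 1(b), naturality, and the identities $\iota_{f\xi}=\iota_\xi f$ and $[\xi,d\iota_\eta]=d\iota_{[\xi,\eta]}$.

**(ii)** We have $b(Q)\mathbf M=\mathbf M^\circ$. Indeed, the factors with $\ell_i\ge1$ are jointly surjective by Lemma 2, and contractions of $\Omega^k$ span $\Omega^{k-1}$ for $1\le k\le n$.

**(iii)** We have $\pi_1(t)v=b(\bar t)v$ for $t\in T$ and $v\in\mathbf M^{\rm cl}$. To see this, take $t\in T_\ell$. On a summand of level vector $\ell$, use Cartan's formula in (2). On a summand of level vector $\ell'\ne\ell$, some $\ell'_i<\ell_i$, because $\ell'$ is a permutation of $\ell$. Then both sides vanish.

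Combining (iii) with (4), we get
$$u_tv=\operatorname{tr}(b(\bar t)v)\qquad\big(t\in\mathfrak d^NT,\ v\in(\mathbf M^{\rm cl})^{S_r}\big).\tag{5}$$

**Proposition 6.** *$L(\mathbf M)$ is simple, and it lies in every nonzero $\mathcal V$-submodule of $(\mathbf M^{\rm cl})^{S_r}$. Moreover,*
$$\operatorname{Ann}_UL(\mathbf M)=\operatorname{Ann}_U\mathbf M^\circ\neq0.$$

*Proof.* Let $Y$ be such a submodule. Then $\mathfrak d^NY$ is an $\mathcal E_r\rtimes S_r$-submodule, and it is nonzero by torsion-freeness. So $\mathfrak d^NY=\mathbf M$. By (5), (i) and (ii),
$$Y\supset\sum_tu_tY=\operatorname{tr}\big(b(Q)\,\mathfrak d^NY\big)=\operatorname{tr}(\mathbf M^\circ)=L(\mathbf M).\tag{6}$$

Next let $a\in U$ kill $L(\mathbf M)$. Fix $q\in Q$ and $v\in\mathbf M$, and define
$$\psi_\sigma:A_r\to\mathbf M,\qquad\psi_\sigma(g)=\sigma\,a\,b(q)\,gv .$$
Since $a$ commutes with $S_r$, we have $\sum_\sigma\psi_\sigma=0$. Let $A_r\otimes A_r$ act on $\operatorname{Hom}_{\mathbb C}(A_r,\mathbf M)$ by $((f\otimes f')\psi)(g)=f\psi(f'g)$.

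The operator $a\,b(q)$ is a differential operator on the $A_r$-module $\mathbf M$. Hence $\psi_\sigma$ is killed by a power $\Gamma_\sigma^p$ of the graph ideal
$$\Gamma_\sigma=(\sigma(f)\otimes1-1\otimes f:\ f\in A_r).$$
It follows that $\psi_1$ is killed by $\Gamma_1^p+\prod_{\sigma\ne1}\Gamma_\sigma^p$. This ideal contains a power of $\mathfrak d\otimes1$, because $S_r$ acts freely off the diagonals. Torsion-freeness gives $\psi_1=0$. By (ii), $a$ kills $\mathbf M^\circ$. So the two annihilators agree.

The last identity in (2) gives $A_r\mathbf M^\circ=\mathbf M$, so $\mathbf M^\circ\ne0$. Equality of annihilators now gives $L(\mathbf M)\ne0$, and (6) gives simplicity.

Finally, every map $\phi:\{1,\dots,r+1\}\to\{1,\dots,r\}$ satisfies $\mathfrak d_{r+1}\subset J_\phi$. As in (3), the space $\mu(\mathfrak d_{r+1}^p\mathcal V^{\otimes(r+1)})$ kills $\mathbf M$ for large $p$. It contains $\mu(g\,\xi^{\otimes(r+1)})$ for a nonzero symmetric $g\in\mathfrak d_{r+1}^p$ and $\xi\neq0$. This element is nonzero by PBW. ∎

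**Proposition 7.** *If $\mathbf M,\mathbf M'$ are admissible and $L(\mathbf M)\cong L(\mathbf M')$, then they have the same number of points and $\mathbf M\cong\mathbf M'$.*

*Proof.* Identify the two simple modules and call them $L$. Let the numbers of points be $r\ge r'$. We may assume $r\ge1$. Use Lemma 5 with a common bound on the orders, and take $N$ large enough for both modules.

By (6), the $u_t$ do not all kill $L$. Lemma 5 therefore forces $r'=r$. It also forces $\ell\le\ell'$ coordinatewise for some level vectors $\ell\in O$ and $\ell'\in O'$. By symmetry, the coordinate sums are equal. Hence $O=O'$.

Consider the $\mathcal E_r\rtimes S_r$-module $H=\operatorname{Hom}_{\mathbb C}(\mathfrak d^NQ,L)$, with
$$(g\psi)(q)=\psi(gq),\qquad(\xi\psi)(q)=\xi\psi(q)-\psi(\xi q),\qquad(\sigma\psi)(q)=\psi(\sigma^{-1}q).\tag{7}$$
By (i), the map
$$\Phi:\mathbf M\to H,\qquad\Phi(v)(q)=\operatorname{tr}(b(q)v),$$
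is a homomorphism. It is nonzero by (6), hence injective. Since $\mathbf M=A_rL$, its image is $A_r\Phi(L)$.

For $v\in L$, formula (5) says $\Phi(v)(\bar t)=u_tv$. This depends only on the $U$-module $L$. So $\mathbf M$ and $\mathbf M'$ have the same image in $H$. They are therefore isomorphic over $\mathcal E_r\rtimes S_r$, and by Lemma 3(a) the isomorphism respects all slots. ∎

Now let $M$ be reduced and tight, and form the symmetric module $\operatorname{Ind}M=\bigoplus_\sigma\sigma M$. It is semisimple of finite length over $\mathcal E_r$. Averaging projections shows that it is semisimple over $\mathcal E_r\rtimes S_r$. By Lemma 3(a), its simple summands $\mathbf M_1,\dots,\mathbf M_c$ are admissible.

The $\mathcal V$-isomorphism $\operatorname{tr}:M\to(\operatorname{Ind}M)^{S_r}$ gives
$$M^{\rm cl}\cong\bigoplus_{j=1}^c(\mathbf M_j^{\rm cl})^{S_r},\qquad M^\circ\cong\bigoplus_{j=1}^cL(\mathbf M_j).\tag{8}$$
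By Frobenius reciprocity, Dixmier's lemma and Lemma 3(a), the dimension of $\operatorname{End}(\operatorname{Ind}M)$ is the number of $\sigma$ with $M^\sigma\cong M$. Consequently,
$$M^\circ\text{ is simple}\iff M^\sigma\not\cong M\text{ for all }\sigma\ne1.\tag{9}$$

**Proof of Theorem A.** Condition 1 is necessary, since $\mathcal E_r$-submodules are $\mathcal V$-submodules and the constants form a proper submodule of $A$.

By (2), every differential from degree $k$ to degree $k+1\le n$ is nonzero. So in a de Rham slot of degree $k\geq 1$, the incoming differential has a nonzero image. For $k<n$ this image is proper, since the outgoing differential kills it. Hence condition 2 is necessary.

Assume conditions 1 and 2. By Lemma 4(a), $M^+$ is tight, and it is reduced by construction. The map defining $(M^+)^\circ$ factors as
$$(M^+)^-\longrightarrow M\longrightarrow M^+ .$$
The first arrow is the product of the differentials into the degree-$n$ slots of $M$. The second is the product of the differentials out of its degree-$0$ slots.

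By faithful flatness, injectivity and surjectivity of $d_i$ are unaffected by changing the degree of another slot. So the first arrow is surjective by condition 2, and the second is injective by Lemma 4(b). Thus $M\cong(M^+)^\circ$ as $\mathcal V$-modules. Applying (9) to $M^+$ finishes the proof. ∎

## 6. Every non-faithful simple module occurs

**Proposition 8.** *Every nonzero two-sided ideal $\mathfrak a$ of $U$ contains $\mu(\mathfrak d_m^p\mathcal V^{\otimes m})$ for some $m,p\ge1$.*

*Proof.* Choose $m\ge1$ such that $\mathfrak a$ has an element of PBW degree $m$. Each $a\in\mathfrak a$ of degree $\le m$ is uniquely of the form $\sum_{j\le m}\mu(a_j)$ with $a_j\in(\mathcal V^{\otimes j})^{S_j}$. The top components $a_m$ form a nonzero $\mathcal V$-submodule $W\subset\mathcal V^{\otimes m}$.

Under the adjoint action, $e_1(f,\xi)\zeta=-\zeta(f)\xi$. So $\mathcal V^{\otimes j}$ is a symmetric $j$-point module of order $\le1$. By (1),
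$$c_1\big((\delta f)^2\xi\otimes\eta\big)\zeta=-2\,\zeta(f)\big(\eta(f)\xi+\xi(f)\eta\big).$$
In local coordinates take $f=f_a$, $\xi=\partial_a$ and $\eta=\partial_b$. This produces a nonzero multiple of each matrix unit. Hence $c_1(Q_1)$ acts as all of $\operatorname{End}_A\mathcal V$.

Apply Lemma 5 with $r=m$, $s=1$ and $\ell=(1,\dots,1)$. The adjoint action of $u_t$ preserves $\mathfrak a$, and it kills $a_j$ for $j<m$. By (4),
$$\mathfrak a\supset\mu\operatorname{tr}\big(\mathfrak d^N\operatorname{End}_{A_m}(\mathcal V^{\otimes m})\,W\big)=\mu\operatorname{tr}\big(\mathfrak d^N\mathfrak b\,\mathcal V^{\otimes m}\big).$$
Here $\mathfrak b\subset A_m$ is the ideal obtained by pairing $W$ with the $A_m$-dual of $\mathcal V^{\otimes m}$. It is nonzero and $\mathcal V$-stable.

Let $x\in X^m$ have pairwise distinct coordinates. Since $X$ is affine, the diagonal vector fields span $T_xX^m$. Take a nonzero element of $\mathfrak b$ with the least order of vanishing at $x$. That order must be $0$, since otherwise some vector field would lower it. So $\mathfrak b$ has no zeros off the diagonals, and it contains a power of $\mathfrak d$. Therefore
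$$\mathfrak a\supset\mu\operatorname{tr}(\mathfrak d^p\mathcal V^{\otimes m})$$
for some $p\ge2$.

The bracket $\mathcal V^{\otimes2}\to\mathcal V$ kills $I^2\mathcal V^{\otimes2}$, because
$$[\xi,f\eta]-[f\xi,\eta]=\xi(f)\eta+\eta(f)\xi$$
is $A$-bilinear in $\xi$ and $\eta$. Hence $\mu(\sigma t)=\mu(t)$ for all $t\in\mathfrak d^2\mathcal V^{\otimes m}$ and $\sigma\in S_m$. On this space $\mu\operatorname{tr}=m!\,\mu$, and the claim follows. ∎

**Proposition 9.** *A nontrivial simple $\mathcal V$-module $Y$ with $\operatorname{Ann}_UY\ne0$ embeds in $M^{\rm cl}$ for some reduced tight module $M$.*

*Proof.* By Proposition 8, there is a least $r\ge0$ such that
$$\mu(\mathfrak d_{r+1}^p\mathcal V^{\otimes(r+1)})Y=0$$
for some $p\ge1$. Since $Y$ is nontrivial, $r\ge1$.

Make $H=\operatorname{Hom}_{\mathbb C}(\mathfrak d_r^p\mathcal V^{\otimes r},Y)$ an $\mathcal E_r$-module by the first two formulas in (7). The map
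$$j:Y\to H,\qquad j(y)(t)=\mu(t)y,$$
is $\mathcal V$-linear. It is nonzero by the minimality of $r$.

For $z=\sum_kg_k\otimes\xi_k\in Z_p$ and $t\in\mathfrak d_r^p\mathcal V^{\otimes r}$, we have
$$(z\,j(y))(t)=\mu\Big(\sum_kg_kt\otimes\xi_k\Big)y=0,$$
because the tensor in parentheses lies in $\mathfrak d_{r+1}^p\mathcal V^{\otimes(r+1)}$. Since $Z_p$ commutes with $A_r$, it kills $A_rj(Y)$.

The $\mathcal E_r$-module $A_rj(Y)$ is cyclic, so it has a simple quotient $M$. The image of $Y$ generates $M$, so $Y$ embeds in $M$.

Each $I_{ab}M$ is $0$ or $M$. If $\mathfrak d_rM=0$, then some $I_{ab}M=0$. Using $A_r/I_{ab}\cong A_{r-1}$, we may then regard $M$ as a simple $\mathcal E_{r-1}$-module killed by the corresponding $Z_{2p}$. This descent stops, since $\mathfrak d_1=A$. By Lemma 3(c), $Y$ embeds in a tight module $M$.

If $d_iY\ne0$ for a de Rham slot $i$, then $d_i$ embeds $Y$ in the module obtained by raising that degree. This module is tight by Lemma 4(a). Degrees are at most $n$, so after finitely many such steps $Y\subset M^{\rm cl}$.

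If $M$ now had a de Rham slot of degree $0$, Lemma 4(b) would give $M=A$ and $Y\subset\mathbb C$. So $M$ is reduced. ∎

**Proof of Theorem B.** The map is well defined by Proposition 6 and injective by Proposition 7. The trivial module corresponds to $r=0$. Let $Y$ be any other simple module with nonzero annihilator. By Proposition 9 and (8), $Y$ embeds in $(\mathbf M_j^{\rm cl})^{S_r}$ for some admissible $\mathbf M_j$. By Proposition 6, $Y\cong L(\mathbf M_j)$. ∎

## 7. The Witt algebras

Let $X=(\mathbb C^\times)^n$. Taylor expansion along the diagonal, in the coordinates $(x,xe^y)$, identifies the Lie–Rinehart algebra $(A\otimes\mathcal V)/I^{s+1}(A\otimes\mathcal V)$ with $\mathcal V\ltimes(A\otimes\mathfrak g_s)$. Passing to enveloping algebras gives the known isomorphism (cf. [BI])
$$R_s\cong\mathcal D\otimes U(\mathfrak g_s),\qquad D(u,m)\mapsto D(u,m)\otimes1+x^m\otimes\gamma(u,m).$$
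In the basis $dx_a/x_a$ of $\Omega^1$, the module $\Omega^k\otimes_AP$ becomes $P\otimes\Lambda^k$.

**Proof of Corollary C.** We have $F=P\otimes V_1\otimes\dots\otimes V_r$, where $P=\bigoplus_\nu P_\nu$ is the scalar-valued version of $F$. The algebra $\mathcal D^{\otimes r}$ acts on $P$ as follows. The $i$th copy of $D(u,0)$ multiplies by $(u|p_i)$, and
$$(\rho_i(x^m)\varphi)(p)=\lambda_i^m\varphi(p_1,\dots,p_i-m,\dots,p_r).$$
Thus $F$ is an $r$-point module with the stated action of $\mathcal W_n$. On $P_\nu$, the operator $\tau_{ij}^m=\rho_i(x^m)\rho_j(x^{-m})$ is $(\lambda_i/\lambda_j)^m$ times a translation.

*Simplicity as an $r$-point module.* A nonzero submodule of $P$ is graded by $\nu$. Taking finite differences, we find a nonzero constant in it, and this constant generates $P$. So $P$ is simple. By Dixmier's lemma and the density theorem, $F$ is a simple $r$-point module.

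*Tightness.* If $\lambda_i=\lambda_j$ with $i\ne j$, the constants are killed by $I_{ij}$. Then $F$ is not tight, by Lemma 3(b).

Suppose the $\lambda_i$ are distinct. For each $i\neq j$ choose $m$ with $\lambda_i^m\ne\lambda_j^m$. Then $\tau_{ij}^m-1\in I_{ij}$ is injective and locally finite on $F$, so it maps each $\mathcal E_r$-submodule $K$ onto itself. Hence $\mathfrak dK=K$, and $F$ is tight by Lemma 3(a).

*De Rham slots.* Slot $i$ is de Rham of degree $k$ exactly when $V_i\cong\Lambda^k$. In that case $d_i\varphi=p_i\wedge\varphi$. In degree $n$, the image of $d_i$ consists of the functions vanishing where $p_i=0$. This is all of $F$ exactly when $r=1$ and $\alpha\notin\mathbb Z^n$. Also, $F$ is the one-point module $A$ exactly when $r=1$, $V_1\cong\Lambda^0$ and $\alpha\in\mathbb Z^n$.

*Twists.* Twisting permutes the pairs $(\lambda_i,V_i)$. The $r$-point module $F$ determines each $V_i$. It also determines the ratios $\lambda_i/\lambda_j$, through the eigenvalues of the $\tau_{ij}^m$. Conversely, multiplication by $\zeta^{\nu-\alpha}$ on $F_\nu$ identifies the modules with parameters $(\lambda_i)$ and $(\zeta\lambda_i)$.

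Passing to $F^+$ replaces each $\Lambda^0$ by $\Lambda^1$. This creates no new isomorphisms among the $V_i$ when $\Lambda^1$ does not occur among them. Theorem A now gives both assertions. ∎

**Proof of Corollary D.** We first recall a standard fact, with its proof. Let $B,C$ be complex algebras of countable dimension, and let $M$ be a simple $B\otimes C$-module that is faithful over $B$.

For a nonzero ideal $J\subset B$, we have $JM=M$, and $J$ kills no nonzero vector. So $B$ is prime. A bimodule map $\theta:J\to B$ induces an endomorphism
$$\sum j_kv_k\mapsto\sum\theta(j_k)v_k$$
of $M$. It is well defined because $j\theta(j_k)=\theta(j)j_k$ for $j\in J$. By Dixmier's lemma, $\theta$ is a scalar.

It follows that $\operatorname{Ann}M=B\otimes\operatorname{Ann}_CM$. Otherwise, take a shortest nonzero relation $\sum b_k\otimes c_k\in\operatorname{Ann}M$ with the $c_k$ independent modulo $\operatorname{Ann}_CM$. Among relations with these $c_k$, the first coefficients form a nonzero ideal $J$. By minimality, the assignments $b_1\mapsto b_k$ are well-defined bimodule maps, hence scalars $z_k$, with $z_1=1$. Then $\sum z_kc_k$ kills $JM=M$, a contradiction.

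Now let $\mathfrak a$ be a nonzero primitive ideal other than the augmentation ideal. Twists of a reduced tight module $M$ give isomorphic $\mathcal V$-modules $M^\circ$. So Theorem B and Proposition 6 give $\mathfrak a=\operatorname{Ann}_UM^\circ$ for some reduced tight module $M$ over $\mathcal D^{\otimes r}\otimes U(\mathfrak g_s)^{\otimes r}$.

Let $\mathfrak p_i$ be the annihilator of $M$ in the $i$th copy of $U(\mathfrak g_s)$. By the fact above, $\mathfrak p_i$ is prime. The Goldie quotient ring of $U(\mathfrak g_s)/\mathfrak p_i$ has centre $\mathbb C$, since a central element defines a bimodule map on a nonzero ideal. The Dixmier–Moeglin theorem [Di, Mo] states that, in the enveloping algebra of a finite-dimensional complex Lie algebra, a prime ideal with this property is primitive. So $\mathfrak p_i=\operatorname{Ann}V_i$ for a simple $\mathfrak g_s$-module $V_i$.

Form $F$ from these $V_i$, any $\alpha$, and distinct $\lambda_i$. It is tight. By the fact above and the simplicity of the ring $\mathcal D^{\otimes r}$, the modules $F$ and $M$ have the same annihilator in $R_s^{\otimes r}$. They have the same de Rham slots, since slot $i$ is de Rham of degree $k$ exactly when $\mathfrak p_i=\operatorname{Ann}\Lambda^k$.

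In such a slot, $d\iota_\xi$ is given on both modules by the same element of
$$\mathcal D\otimes\operatorname{End}\Lambda^k=\mathcal D\otimes U(\mathfrak g_s)/\mathfrak p_i .$$
An element $a\in U$ kills $M^\circ$ exactly when $a\prod_{i\text{ de Rham}}d_i\iota_{i,\xi_i}$ kills $M$ for all $\xi_i\in\mathcal V$. The same holds for $F$. Hence $\mathfrak a=\operatorname{Ann}_UF^\circ$. By (8) and Proposition 6, each simple summand of the weight module $F^\circ$ has annihilator $\mathfrak a$. ∎
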